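\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\def\AA{{\mathbb A}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cB{{\mathcal B}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cY{{\mathcal Y}}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{mainprop}[maintheorem]{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title[Dimension growth with an absolute constant]{The dimension growth conjecture with an absolute constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an integral subvariety $X$ of $\PP^n_\QQ$ of degree $d\geq 3$ has at most $c\,d^2(2B+1)^{\dim X}$ rational points of height at most $B$, where $c$ is an absolute constant. Castryck, Cluckers, Dittmann and Nguyen obtained the bound $c(n)d^{e(n)}B^{\dim X}$ for $d\geq 5$. Later estimates that are quadratic in $d$, or that cover the degrees $3$ and $4$, lose a power of $\log B$ or a factor $B^\varepsilon$, and their constants depend on $n$. Our bound fails for $d=2$, and for every $d\geq 3$ and every integer $B\geq d/2$ it is attained up to the value of $c$. For hypersurfaces it says that the Schwartz--Zippel estimate can be squared: an absolutely irreducible form of degree $d\geq3$, in any number of variables, vanishes on a proportion $O((d/q)^2)$ of an integer box of side $q$.
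\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{}
The dimension growth conjecture of Heath-Brown and Serre predicts that a non-linear integral projective variety has hardly more rational points of bounded height than a linear space of dimension one less. After work of Heath-Brown \cite{HB} and of Browning, Heath-Brown and Salberger \cite{BHS}, it was proved by Salberger \cite{Sal23}, uniformly in the variety when the degree $d$ is at least $4$. Castryck, Cluckers, Dittmann and Nguyen \cite{CCDN} showed that for $d\geq 5$ there is no loss in the height aspect, and that the constant is polynomial in $d$.

Their exponent of $d$ was lowered in \cite{CDHNV}. At the price of logarithmic factors it was brought down to $2$ for hypersurfaces by Binyamini, Cluckers and Novikov \cite{BCN} and Binyamini, Cluckers and Kato \cite{BCK}, and in arbitrary codimension by Dehennin \cite{Deh}. Cluckers and Glazer \cite{CG} showed that no smaller exponent works in all dimensions. Very recently, Huang and Liu \cite{HL} gave a proof of the uniform conjecture for $d=3$, with a factor $B^\varepsilon$.

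In all these results the constant depends on the dimension of the ambient space. The main purpose of this paper is to remove that dependence. We do so for every $d\geq 3$, with exponent $2$ in the degree and with no loss in the height.

\subsection{}
The height of a point of $\PP^n(\QQ)$ is the largest absolute value of its coordinates, when these are chosen to be coprime integers. For $X\subseteq\PP^n$, let $N(X,B)$ count the rational points of $X$ of height at most $B$. The results to be compared are the following, for an integral variety $X\subseteq \PP^n_\QQ$ of degree $d$ and dimension $m$, and for $B>2$.

\begin{quote}\textbf{Known uniform bounds.} One has
\begin{align*}
N(X,B)&\leq c(n)\,d^{e(n)}B^m &&\text{if } d\geq 5 &&\text{\cite[Theorem 1]{CCDN}},\\
N(X,B)&\leq c(n)\,d^2B^m(\log B)^{\kappa(n)} &&\text{if } d\geq 4 &&\text{\cite[Theorem 3]{Deh}},\\
N(X,B)&\leq c(n,\varepsilon)\,B^{m+\varepsilon} &&\text{if } d=3 &&\text{\cite[Theorem 1.1]{HL}}.
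\end{align*}
\end{quote}

For integral $B$, adding a free variable multiplies $N(X,B)$ by at least $2B+1$. A bound that is uniform in the dimension must therefore be measured against $(2B+1)^m$.

\begin{maintheorem}[Dimension growth with an absolute constant]\label{thm:main}
There is an absolute constant $c$ such that
\[
N(X,B)\leq c\,d^2\,(2B+1)^{\dim X}
\]
for all $n$, all integral projective varieties $X\subseteq\PP^n_\QQ$ of degree $d\geq 3$, and all $B\geq 1$.
\end{maintheorem}

\subsection{Integral points on hypersurfaces}
A \emph{box of side $q$} is a set $a+\{0,\dots,q-1\}^n$ with $a\in\ZZ^n$. We write $h(f)$ for the homogeneous part of highest degree of a polynomial $f$. By the Schwartz--Zippel lemma, a polynomial of degree $d$ vanishes on a proportion at most $d/q$ of such a box. Theorem \ref{thm:main} will be deduced from the following statement, in which this proportion is squared.

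\begin{maintheorem}[Affine hypersurfaces]\label{thm:aff}
There is an absolute constant $c$ with the following property. Let $f\in\ZZ[x_1,\dots,x_n]$ have degree $d$, with $h(f)$ absolutely irreducible. Suppose that $d\geq 5$, or that $f$ is homogeneous and $d\geq 3$. Then $f$ has at most $c\,d^2q^{n-2}$ zeros in any box of side $q$.
\end{maintheorem}

This improves \cite[Theorem 4]{CCDN}, where the bound is $c(n)d^{e(n)}q^{n-2}$.

\subsection{Lower bounds}
Theorem \ref{thm:main} is sharp in $d$, $B$ and $\dim X$ simultaneously.

\begin{mainprop}\label{prop:lower}
For all $d\geq 3$ and $m\geq 2d-2$ there is an integral hypersurface $X\subseteq\PP^{m+1}_\QQ$ of degree $d$ such that
\[
N(X,B)\geq \tfrac1{20}\,d^2(2B+1)^m
\]
for all integers $B\geq d/2$.
\end{mainprop}

\subsection{An example and a question}
The quadric $xy=zw$ has $\gg B^2\log B$ points of height at most $B$, so the hypothesis $d\geq 3$ is necessary. We do not claim that the factor $d^2$ is optimal when $m$ or $B$ is small compared with $d$. For low-dimensional varieties, smaller exponents are obtained in \cite{CG,Deh}, with logarithmic factors. It would be interesting to know the order of magnitude of the largest value of $N(X,B)$ for every triple $(d,m,B)$.

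\subsection{Structure of the paper}
Induction on the number of variables loses a constant at each step. We instead slice only once, along integer vectors with boundedly many non-zero entries. Such vectors exist provided that what we require of a slice can be certified by a polynomial whose degree in these vectors is bounded independently of $n$ and $d$. Sections \ref{sec:large} and \ref{sec:small} prove the estimates needed on the slices.

Section \ref{sec:large} treats surfaces of large degree by Heath-Brown's $p$-adic determinant method \cite{HB}. The use of Wronskians to obtain quadratic dependence on $d$ comes from \cite{BCN}. To avoid logarithms we bound the Taylor coefficients of the equation by applying Siegel's lemma to integer-valued polynomials.

Section \ref{sec:small} treats bounded degree, including $d=3$ and $d=4$. The gain from the tangent plane of a cubic surface goes back to Salberger \cite{Sal15} and is also used in \cite{HL}. The gain from large coefficients is due to Ellenberg--Venkatesh \cite{EV} and Walsh \cite{Walsh}. Its formulation by complementary minors, its use for cones, and the summation over linear subspaces have counterparts in \cite{HL}. Changing the modulus one prime at a time is an idea of Salberger \cite{Sal23}, which we iterate by means of Ramsey's theorem. No result of \cite{HL} is used.

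The slicing is carried out in Section \ref{sec:proofs}, the passage to higher codimension in Section \ref{sec:proj}, and Proposition \ref{prop:lower} is proved in Section \ref{sec:lower}.

\section{The determinant method for surfaces of large degree}\label{sec:large}

\subsection{Conventions and known bounds}
Algebraic sets are taken over $\overline\QQ$, and irreducibility refers to this field unless stated otherwise. The degree of an algebraic set is the sum of the degrees of its components. The letter $\cB$ denotes a box of side $q$, and $Y(\cB)=Y\cap\cB$. The \emph{height of a line} in $\AA^n$ with rational direction is the height of that direction. We write $|\cdot|$ for the maximum norm and $\partial_v$ for the derivative along $v$. Outside Section \ref{sec:small}, implied constants are absolute unless indicated.

The trivial bound, obtained by cutting with coordinate hyperplanes (see \cite[Section 4.1]{CCDN}), is
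\begin{equation}\label{eq:triv}
\#Y(\cB)\leq \deg(Y)\,q^{\dim Y}.
\end{equation}
Applied to a reduction of $Y$, the same argument shows that the integral points of $Y$ occupy at most $\deg(Y)p^{\dim Y}$ classes modulo a prime $p$. For an irreducible $Y\subseteq\AA^n$ of degree $e$, Pila \cite[Theorem A]{Pila} proved
\begin{equation}\label{eq:pila}
\#Y(\cB)\ll_{n,e,\varepsilon} q^{\dim Y-1+1/e+\varepsilon}.
\end{equation}
For an irreducible curve $\Gamma\subseteq\PP^n$ of degree $e$, there is the bound
\begin{equation}\label{eq:bcn}
N(\Gamma,B)\ll_n e^2B^{2/e}(\log 3B)^{\kappa}
\end{equation}
with $\kappa$ absolute, see \cite{BCN} or \cite[Theorem 1]{BCK}. If $Y$ or $\Gamma$ is not defined over $\QQ$, then \eqref{eq:pila} and \eqref{eq:bcn} follow by intersecting with a conjugate.

The goal of this section is the following result.

\begin{prop}\label{prop:surface}
There is an absolute constant $k\geq 5$ with the following property. If $S\subseteq\AA^3$ is an irreducible surface of degree $d>k$ defined over $\QQ$, then all but $O(d^2q)$ points of $S(\cB)$ lie on lines contained in $S$ of height at most $q$.
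\end{prop}

\subsection{Ordinary points}
Put $s=\binom{k+3}{3}$. The value of $k$ will be fixed in Lemma \ref{lem:class}. For a polynomial $f$ in three variables write $f(x+t)=\sum_\beta f_\beta(x)t^\beta$.

\begin{definition}
Over any field, a zero $x$ of $f$ is \emph{ordinary} if $\nabla f(x)\neq0$ and every non-zero polynomial of degree at most $k$ has order less than $s$ in the local ring of $\{f=0\}$ at $x$.
\end{definition}

Equivalently, the linear map
\[
(A,C)\longmapsto A(t)+C(t)f(x+t) \bmod (t)^s\qquad(\deg A\leq k,\ \deg C\leq s-2)
\]
is injective. We call its maximal minors the \emph{Wronskians}. They are fixed integral forms in the $f_\beta(x)$ with $|\beta|<s$, and depend only on $k$. An ordinary point lies on exactly one component of $\{f=0\}$, and that component has degree greater than $k$.

\begin{lem}\label{lem:generic}
In characteristic zero, a general point of an irreducible surface of degree greater than $k$ is ordinary.
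\end{lem}

\begin{proof}
Let $K$ be the function field, and let $u\in K^s$ be the vector of monomials of degree at most $k$. Its entries are linearly independent over the constants. Let $V_a\subseteq K^s$ be spanned by the derivatives of $u$ of order at most $a$ with respect to two algebraically independent coordinates. If $V_a=V_{a+1}$, then $V_a$ is stable under both derivations, so its reduced echelon basis has constant entries. Since $u\in V_a$, this forces $V_a=K^s$. Hence $V_{s-1}=K^s$, which is the assertion.
\end{proof}

From now on, $f\in\ZZ[t_1,t_2,t_3]$ is a primitive equation of the surface $S$, of degree $d$.

\begin{lem}\label{lem:class}
For a suitable absolute $k$ and all large $q$, the following holds. Let $p\geq q^{1/8}$ be prime, and let $x\in S(\cB)$ reduce to an ordinary zero of $f \bmod p$. Then the points of $S(\cB)$ congruent to $x$ modulo $p$ lie on a curve of degree $O(1)$.
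\end{lem}

\begin{proof}
We use \cite[Lemma 2.4]{Sal07}. Let $\cO$ be a noetherian local ring containing $\ZZ_{(p)}$, and let $\mathfrak m$ be the maximal ideal of $\cO/p\cO$. Let $n_1\leq n_2\leq\cdots$ be the sequence in which $a\geq 0$ occurs $\dim\mathfrak m^a/\mathfrak m^{a+1}$ times. The lemma says that the determinant of the values of $r$ elements of $\cO$ under $r$ local homomorphisms $\cO\to\ZZ_{(p)}$ is divisible by $p^{n_1+\dots+n_r}$.

Translate $x$ to $0$, and let $\cO$ be the localization of $\ZZ[t]/(f)$ at $(p,t)$. Then $\cO/p\cO$ is regular of dimension two, so $n_1+\dots+n_s\gg s^{3/2}$. Fix $k$ so large that this sum exceeds $8(k+1)s$. The determinant of the $s$ monomials of degree at most $k$, evaluated at any $s$ points of the class, has absolute value at most $s!\,q^{ks}\leq q^{(k+1)s}$. It therefore vanishes, and some non-zero $G\in\ZZ[t]$ of degree at most $k$ vanishes at all points of the class.

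Let $G_1$ be a primitive $\QQ$-irreducible factor of $G$ vanishing at one of these points. Since $x$ is ordinary modulo $p$, the order of $G_1$ in $\cO/p\cO$ is less than $s$. For the ring $\cO/(G_1)$ we thus have $\dim\mathfrak m^a/\mathfrak m^{a+1}\leq s$ for all $a$, and $n_1+\dots+n_r\geq r^2/(2s)-r$. Choose two variables such that $G_1$ involves the third, and take the $r=\binom{k'+2}{2}$ monomials of degree at most $k'$ in these two. For a large absolute $k'$ we have $r^2/(2s)-r>8(k'+1)r$. As before, a non-zero combination $G_2$ of these monomials vanishes at all points of the class with $G_1=0$. It is coprime to $G_1$, and the curves $G_1=G_2=0$ cover the class.
\end{proof}

\subsection{The size of the Taylor coefficients}
Put $\lambda=\operatorname{lcm}(1,\dots,5d)$, so that $\log\lambda\ll d$. The point of the next lemma is that it involves $\log(q/d)$ and not $\log q$.

\begin{lem}\label{lem:height}
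Let $q\geq 3d$ and $L=d\log(q/d)$. For all but $5d^2q$ points $x\in S(\cB)$ there is a positive integer $c_x$, without prime factors greater than $5d$, such that for all $\beta$
\[
\lambda^{\beta_1+\beta_2+\beta_3}f_\beta(x)/c_x\in\ZZ\qquad\text{and}\qquad |f_\beta(x)|/c_x\leq \exp(O(L)).
\]
\end{lem}

\begin{proof}
We may take $\cB=\{0,\dots,q-1\}^3$. The integer-valued polynomials of degree at most $5d$ have the basis $\binom t\alpha=\prod_i\binom{t_i}{\alpha_i}$, with $r=\binom{5d+3}{3}$ elements. For complex $t$ with $|t|\leq q$ we have
\[
\sum_\alpha\left|\binom t\alpha\right|\leq\sum_\alpha\prod_i\binom{q+\alpha_i-1}{\alpha_i}=\binom{3q+5d}{5d}\leq\exp(O(L)).
\]
The multiples of $f$ span a subspace of dimension $\binom{4d+3}{3}>r/2$, so vanishing on $S(\cB)$ imposes fewer than $r/2$ independent conditions. By Siegel's lemma, there is a non-zero integer-valued $G$ of degree at most $5d$ that vanishes on $S(\cB)$ and satisfies $|G(t)|\leq\exp(O(L))$ for complex $|t|\leq q$.

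Write $G=f^aH$ with $f\nmid H$, and discard the at most $5d^2q$ zeros of $H$ in $S(\cB)$. Let $x$ be a remaining point. Then $a\geq1$. For $1\leq b\leq 5d$, the polynomial
\[
\binom{\lambda T}{b}=\frac{\lambda T}{b}\prod_{0<i<b}\Big(\frac{\lambda T}{i}-1\Big)
\]
has integer coefficients. As $G(x+t)$ is integer-valued, it follows that $G(x+\lambda t)\in\ZZ[t]$. Let $c_x$ be the content of $f(x+\lambda t)$. It divides $\lambda^d$, and the first assertion holds. By Gauss's lemma $c_x^aH(x+\lambda t)\in\ZZ[t]$, so $|c_x^aH(x)|\geq1$.

The Mahler measure is multiplicative and lies between the absolute value of the constant term and the supremum on the unit torus. The factorization
\[
G(x+t)=\big(f(x+t)/c_x\big)^a\cdot c_x^aH(x+t)
\]
thus shows that $f(x+t)/c_x$ has Mahler measure at most $\exp(O(L))$. Its coefficients exceed this measure by a factor of at most $8^d$.
\end{proof}

\subsection{Finishing the proof}

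\begin{proof}[Proof of Proposition \ref{prop:surface}]
Write $q=dR^8$. By \eqref{eq:triv} we may assume that $R$ exceeds any given absolute constant. Call a primitive $v\in\ZZ^3$ \emph{short} if $|v|\leq R$, and put $A=\lfloor R^3\rfloor$. We discard
\begin{itemize}
\item the exceptional points of Lemma \ref{lem:height},
\item the points that are not ordinary,
\item the points $x$ such that, for some short $v$, the polynomial $f(x+Tv)$ is non-zero and has order greater than $A$ at $T=0$.
\end{itemize}
By Lemma \ref{lem:generic}, some Wronskian cuts out a curve of degree $O(d^2)$ on $S$, so there are $O(d^2q)$ points of the second kind.

For the third kind, fix $v$. We may assume $\partial_vf\neq0$. The points in question lie on $\{f=\partial_vf=\dots=\partial_v^Af=0\}$, and on no line of $S$ with direction $v$. By B\'ezout's inequality this set has at most $d^3$ isolated points. Let $\gamma$ be an irreducible curve in it, other than a line with direction $v$. At a general point $y\in\gamma$, take a plane transversal to $\gamma$ that contains the line through $y$ with direction $v$. On this line, $f$ and $\partial_vf$ both vanish to order at least $A$ at $y$. Hence $\gamma$ has multiplicity at least $A$ in the complete intersection $f=\partial_vf=0$, and these curves have total degree at most $d^2/A$. Summing over $v$ gives $O(R^3(d^3+d^2q/A))=O(d^2q)$ points.

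Let $x$ be a remaining point. Call a prime $p\in(dR,2dR]$ \emph{bad for $x$} if
\begin{enumerate}
\item[(i)] $x$ is not an ordinary zero modulo $p$, or
\item[(ii)] for some short $v$, the line $x+\QQ v$ is not contained in $S$ and carries at least $R^6$ other integral points of $S$ congruent to $x$ modulo $p$.
\end{enumerate}
Such primes do not divide $\lambda c_x$. Take a Wronskian $W$ that is non-zero at $x$, of degree $w$ in the Taylor coefficients. By Lemma \ref{lem:height}, $\lambda^{sw}W(x)/c_x^w$ is a non-zero integer of size $\exp(O(L))$. It is divisible by all primes of type (i), so these satisfy $\sum\log p\ll L$.

For type (ii), fix $v$ and write $f(x+Tv)=T^a\psi(T)$ with $\psi(0)\neq0$ and $a\leq R^3$. By Lemma \ref{lem:height}, $\lambda^a\psi(0)/c_x$ is a non-zero integer of size $\exp(O(R^3L))$. The product of the distinct integer roots of $\psi$ divides $\psi(0)$, so each prime that is bad because of $v$ divides this integer to order at least $R^6$. These primes satisfy $\sum\log p\ll L/R^3$, and there are $O(R^3)$ choices of $v$.

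Altogether the bad primes for $x$ satisfy $\sum\log p\ll L=8d\log R$, whereas the sum over all primes in $(dR,2dR]$ is $\gg dR$. Since $R$ is large, at least half of these primes are good for $x$.

Let $Z$ be the set of remaining points that lie on no line in $S$ of height at most $q$. Some prime $p$ is good for at least half of $Z$, and $p\geq dR\geq q^{1/8}$. These points occupy at most $dp^2\leq4d^3R^2$ classes modulo $p$. After rescaling, each class lies in a box of side $O(R^7)$, and by Lemma \ref{lem:class} on $O(1)$ irreducible curves of degree $O(1)$. Each curve contributes $O(R^6)$ points. This follows from \eqref{eq:pila} if the curve is not a line, from (ii) if it is a line with short direction, and trivially for other lines. Hence $\#Z\ll d^3R^8=d^2q$.
\end{proof}

\section{Hypersurfaces of small degree and dimension}\label{sec:small}

\subsection{Formulation of the result}
In this section $d\geq3$ is fixed, and implied constants may depend on it. A form $F$ is \emph{non-degenerate} if $\partial_vF\neq0$ for all $v\neq0$. We use the classical fact that an irreducible surface with two lines through its general point has degree at most two.

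Let $\overline X\subseteq\PP^5$ be an irreducible hypersurface of degree $d$. For $v\in\overline X$, let $C_v$ be the union of the lines in $\overline X$ through $v$. A \emph{curved cone at $v$} is a non-linear three-dimensional component of $C_v$. Let $Z_0$ be the closure of the set of $v$ that have a curved cone or satisfy $C_v=\overline X$. Let $Z_1$ be the closure of the set of $v$ that have a curved cone not contained in $Z_0$. As $\overline X$ varies, $Z_0$ and $Z_1$ form constructible families, so their degrees are $O(1)$.

\begin{lem}\label{lem:cones}
One has $Z_0\neq\overline X$ and $\dim Z_1\leq2$.
\end{lem}

\begin{proof}
Let $v\in\overline X$ be general. Then $C_v\neq\overline X$, since $\overline X$ is not linear. A curved cone at $v$ would meet a general $\PP^3$ through $v$ in at least two lines. A general surface section of $\overline X$ would then have two lines through its general point, which is impossible. So $Z_0\neq\overline X$.

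Let $E$ be the set of pairs $(v,x)$ such that $x\notin Z_0$ lies on a curved cone at $v$ and on no other component of $C_v$. For such a pair we have $v\in C_x\cap Z_0$. A three-dimensional component of $C_x$ is linear and contains $x$. It cannot contain $v$, for it would then be a second component of $C_v$ through $x$. The other components of $C_x$ have dimension at most two and contain $x\notin Z_0$. So the fibre of $E$ over $x$ has dimension at most one, and $\dim E\leq5$. The fibres of $E$ over a dense subset of $Z_1$ have dimension three, whence $\dim Z_1\leq2$.
\end{proof}

\begin{definition}
A polynomial $g$ of degree $d$ in $j+1$ variables is \emph{admissible} if $h(g)$ is irreducible and non-degenerate, and either
\begin{itemize}
\item $j\in\{2,3\}$ and $g(t)=h(g)(t-a)$ for some $a\in\QQ^{j+1}$, or
\item $j=4$, and the set $Z_1$ attached to the projective closure of $\{g=0\}$ meets the hyperplane at infinity in dimension at most one.
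\end{itemize}
\end{definition}

\begin{thm}\label{thm:small}
An admissible $g\in\ZZ[t_0,\dots,t_j]$ has $O(q^{j-1})$ zeros in any box of side $q$.
\end{thm}

We may assume that $g$ is primitive, that $\cB=\{0,\dots,q-1\}^{j+1}$, and that $q$ is large. Put $X=\{g=0\}$ and $X_\infty=\{h(g)=0\}\subseteq\PP^j$. For a polynomial $G$, let $\lVert G\rVert_q$ be the largest absolute value of a coefficient of $G(qt)$. Put
\[
\tau_2=\tfrac9{10},\qquad\tau_3=\tfrac1{20},\qquad\tau_4=0,
\]
and call $g$ \emph{large} if $\lVert g\rVert_q\geq q^{d+\tau_j}$. For $j=4$ this is automatic.

\subsection{A determinant estimate}
Let $Y\subseteq X$ be irreducible, of dimension $i\geq1$ and degree $e\geq2$. Let $E_D$ be the space of restrictions to $Y$ of polynomials of degree at most $D$, and put $s=\dim E_D$. Only finitely many Hilbert functions occur for a given $e$, so $s=eD^i/i!+O_e(D^{i-1})$. Below, $o(1)$ refers to $D\to\infty$ and is uniform for given $e$. Define
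\[
\sigma(Y)=\begin{cases} i+1&\text{if } e=2,\\ i+3/2&\text{if } e=3\text{ and } Y=X,\\ i\,e^{1/i}&\text{otherwise.}\end{cases}
\]
Since $i\,3^{1/i}\geq i+\log3$, we always have $\sigma(Y)\geq i+1$.

\begin{lem}\label{lem:orders}
For every smooth point $x$ of $Y$,
\[
\Sigma:=\sum_{a\geq1}\dim\{G\in E_D:\operatorname{ord}_xG\geq a\}\geq(\sigma(Y)+o(1))\frac{Ds}{i+1}.
\]
\end{lem}

\begin{proof}
The term of index $a$ is at least $s-\binom{a+i-1}{i}$. Summing over the $a$ for which this is positive gives the bound with $i\,e^{1/i}$.

In the first two cases, $Y$ is a hypersurface in its affine span. In suitable coordinates $t_0,\dots,t_i$ centred at $x$, its equation is $t_0+g_2+\dots+g_e$, with $g_b$ homogeneous of degree $b$. Each term of $\Sigma$ is $s$ minus the rank of a matrix depending polynomially on the $g_b$. It therefore suffices to treat general $g_b$. Note also that $\Sigma$ is at least the sum of the orders of the elements of any basis of $E_D$.

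Let $e=3$, and homogenize with a variable $z$. For general $g_2,g_3$, the $i+1$ forms
\[
z,\quad t_0,\quad zt_0+g_2,\quad t_1,\ \dots,\ t_{i-2}
\]
have no common zero on the projective closure of $Y$. Its homogeneous coordinate ring is Cohen--Macaulay, hence a finite free module over the polynomial ring in these forms. This yields a basis of $E_D$ consisting of monomials in these forms, multiplied by finitely many fixed elements. On average over the basis, each of the forms accounts for degree $(1+o(1))D/(i+1)$. On $Y$ we have $t_0=-g_2-g_3$ and $t_0+g_2=-g_3$. So the orders of the forms at $x$, divided by their degrees, are at least $0,2,\frac32,1,\dots,1$. These numbers add up to $i+3/2$.

For $e=2$ use $z,t_0,t_1,\dots,t_{i-1}$ instead. The ratios $0,2,1,\dots,1$ add up to $i+1$.
\end{proof}

Put $\theta(Y)=(j-1)/j$ for $Y\neq X$, and $\theta(X)=(j-\tau_j/d)/\sigma(X)$. Then
\begin{equation}\label{eq:theta}
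\theta(X)<(j-1)/j.
\end{equation}
Indeed, for $d=3$ and $j=2,3,4$ the left side equals $\frac{17}{35}$, $\frac{179}{270}$ and $\frac8{11}$. For $d\geq4$ it is at most $4^{-1/j}$, with strict inequality if $j=2$.

\begin{lem}\label{lem:aux}
Suppose that $g$ is large, let $\eta>0$, and let $q$ be large in terms of $e$ and $\eta$. There are a proper closed subset $Y^*\subseteq Y$ of degree $O_e(1)$ and an integer $D=D(e,\eta)$ with the following property. For each $x\in Y(\cB)\setminus Y^*$ there is a positive integer $\delta_x\leq q^{O_e(1)}$ such that, for every squarefree $\nu\geq q^{\theta(Y)+\eta}$ coprime to $\delta_x$, the points of $Y(\cB)$ congruent to $x$ modulo $\nu$ lie on a hypersurface of degree at most $D$ not containing $Y$.
\end{lem}

\begin{proof}
If some polynomial of degree at most $e$ vanishes on $Y(\cB)$ but not on $Y$, let it cut out $Y^*$. There is then nothing to prove. Otherwise, by Cramer's rule, the polynomials of degree at most $e$ vanishing on $Y$ have a basis with integer coefficients of size $q^{O_e(1)}$. They cut out $Y$, and their differentials span the conormal space at each smooth point, as one sees from the cones over $Y$ (see the proof of \cite[Theorem 1]{Mum}). Let $Y^*$ be the singular locus, and let $\delta_x$ be the absolute value of a non-zero Jacobian minor at $x$ of size $j+1-i$.

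For $p\nmid\delta_x$, Hensel's lemma parametrizes the $\ZZ_p$-points of $Y$ congruent to $x$ by power series with coefficients in $\ZZ_p$, in $i$ of the coordinates of $t-x$. So an integral polynomial of order at least $a$ at $x$ takes values divisible by $p^a$ at these points.

Suppose that the required hypersurface does not exist. Then there are $s$ points in the class of $x$ at which the $s\times r$ matrix $A$ of values of all $r$ monomials of degree at most $D$ has rank $s$. Write $A_I$ for its maximal minors and $\Delta$ for their greatest common divisor. If $A_I\neq0$, the monomials in $I$ form a basis of $E_D$. Their $\ZZ$-span has a basis adapted to the filtration by order at $x$, so $\nu^\Sigma$ divides $A_I$. Thus
\begin{equation}\label{eq:lowerdet}
\Delta\geq\nu^\Sigma.
\end{equation}
Let $w(I)$ be the sum of the degrees of the monomials in $I$, so that $|A_I|\ll_Dq^{w(I)}$. Choosing a basis degree by degree gives $w(I)=(i+o(1))Ds/(i+1)$. For $Y\neq X$ we have $i/\sigma(Y)\leq i/(i+1)\leq\theta(Y)$. Lemma \ref{lem:orders} and \eqref{eq:lowerdet} then give a contradiction when first $D$ and then $q$ is large.

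Now let $Y=X$. The integral kernel of $A$ has the basis $g\,t^\beta$, where $t^\beta$ runs over the $r-s$ monomials of degree at most $D-d$. Let $M$ be the matrix of this basis. By duality of Pl\"ucker coordinates, $A_I=\pm\Delta M_{I^c}$. Let $w_b$ be the sum of the degrees of all monomials of degree at most $b$. The matrix of the polynomials $g(qt)t^\beta$ has maximal minors $M_{I^c}\,q^{w(I^c)-w_{D-d}}$. Multiplication by a non-zero polynomial is injective, so by compactness one of these is $\gg_D\lVert g\rVert_q^{r-s}$ in absolute value. For this $I$ we obtain
\[
\Delta\ll_D q^{\,w_D-w_{D-d}-d(r-s)-\tau_j(r-s)}.
\]
Here $w_D-w_{D-d}-d(r-s)$ is the sum of the degrees of the monomials not divisible by $t_0^d$, which is $(j+o(1))Ds/(j+1)$. Moreover $r-s=(1/d+o(1))Ds/(j+1)$. The exponent is therefore $(j-\tau_j/d+o(1))Ds/(j+1)$, and we again contradict \eqref{eq:lowerdet}.
\end{proof}

\subsection{Varying the modulus}
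We would like to apply Lemma \ref{lem:aux} repeatedly with nearly the same modulus. The difficulty is that a subvariety produced from one modulus may have bad reduction at the primes dividing it. Ramsey's theorem lets us get around this.

\begin{prop}\label{prop:ramsey}
There is $\eta>0$, depending only on $d$, such that if $g$ is large, then all but $O(q^{j-1})$ points of $X(\cB)$ lie on lines contained in $X$ of height at most $q^{1/j-\eta}$.
\end{prop}

\begin{proof}
By \eqref{eq:theta} we can fix positive integers $u$ and $l_0\leq l_1$ with
\[
l_0\geq u\,\theta(X)+1,\qquad l_1\geq u\,\frac{j-1}{j}+1,\qquad l_0+(j-1)(l_1+j)\leq(j-1)u.
\]
Put $\eta=1/u$. Let $\cP$ be a set of primes in $[q^\eta,2q^\eta]$ whose cardinality is a large constant, to be chosen last. The degrees of the algebraic sets below will not depend on that constant. For $S\subseteq\cP$ let $\nu_S$ be the product of the primes in $S$.

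A \emph{system of level $l$ and dimension $i$} assigns to each $l$-element set $S\subseteq\cP$ and each class $\xi$ modulo $\nu_S$ an algebraic set $V(S,\xi)\subseteq X$ of dimension at most $i$ and degree $O(1)$. We require that $V(S,\xi)\neq\emptyset$ for only
\begin{equation}\label{eq:count}
O\big(q^{\eta(l_0+(j-1)l)}\big)
\end{equation}
pairs $(S,\xi)$. We write $V(S,x)$ when $\xi$ is the class of $x$. A point $x$ is \emph{$N$-covered} if there is a set $\cP_x\subseteq\cP$ of $N$ primes such that $x\in V(S,x)$ for all $l$-element sets $S\subseteq\cP_x$.

\emph{The first system.} Discard the $O(q^{j-1})$ points of $X^*(\cB)$. Let $\#S=l_0$. If $\xi$ meets $X(\cB)$ and some proper hypersurface section of $X$, cut out in degree at most $D(d,\eta)$, contains $X(\cB)\cap\xi$, let $V(S,\xi)$ be one such section. Otherwise let it be empty. Only $O(\nu_S^j)$ classes meet $X(\cB)$, so this is a system of level $l_0$ and dimension $j-1$. The integer $\delta_x$ has $O(1)$ prime factors in $\cP$. By Lemma \ref{lem:aux}, every remaining point is thus $(\#\cP-O(1))$-covered.

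\emph{Raising the level.} Let $V$ have level $l$ and dimension at most $j-1$. Call a pair $(S',\xi)$ with $\#S'=l+1$ \emph{active} if, for some $l$-element $S\subseteq S'$, the set $V(S,\xi)$ contains an integral point of the class $\xi$ modulo $\nu_{S'}$. The integral points of each $V(S,\xi)$ occupy $O(p^{j-1})$ classes modulo a further prime $p$. Hence the number of active pairs obeys \eqref{eq:count} with $l+1$ in place of $l$. Assigning $\bigcup_{S\subseteq S'}V(S,\xi)$ to the active pairs raises the level by one, and covered points stay covered. In this way we reach a system of level $l_1$ and dimension $j-1$.

\emph{Lowering the dimension.} Let $V$ have level $l\geq l_1$ and dimension $i$, where $1\leq i\leq j-1$. For an active pair $(S',\xi)$, let $\cY$ be the set of all irreducible components of the sets $V(S,\xi)$ with $S\subseteq S'$. Define $V'(S',\xi)$ as the union of
\begin{itemize}
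\item the members of $\cY$ of dimension less than $i$;
\item the intersections of two distinct members of $\cY$;
\item for each non-linear $Y\in\cY$, the set $Y^*$;
\item for each non-linear $Y\in\cY$, one proper hypersurface section of $Y$, cut out in degree at most $D(\deg Y,\eta)$ and containing $Y(\cB)\cap\xi$, if there is one.
\end{itemize}
For other pairs put $V'(S',\xi)=\emptyset$. This is a system of level $l+1$ and dimension $i-1$.

We claim that for each $N'$ there is $N$ such that a point $x\in X(\cB)$ that is $N$-covered by $V$ either lies on a linear component of some $V(S,x)$, or is $N'$-covered by $V'$. Suppose that the first alternative fails. Colour the $(l+1)$-element sets $S'\subseteq\cP_x$ according to whether $x\in V'(S',x)$. By Ramsey's theorem, it suffices to bound the size of a set $\cQ\subseteq\cP_x$ such that $x\notin V'(S',x)$ for all $S'\subseteq\cQ$.

For each such $S'$, exactly one member of $\cY$ contains $x$. It is then the unique component through $x$ of every $V(S,x)$ with $S\subseteq S'$. Any two $l$-element subsets of $\cQ$ are connected by exchanges of single primes, so this component is one and the same variety $Y$ throughout $\cQ$. It is non-linear, and $x\notin Y^*$. The integer $\delta_x$ attached to $Y$ has $O(1)$ prime factors in $\cP$. If $\cQ$ contained $l+1$ other primes, forming a set $S'$, then Lemma \ref{lem:aux} would give $x\in V'(S',x)$. So $\#\cQ=O(1)$, which proves the claim.

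\emph{Conclusion.} After $j-1$ such steps we have a system of dimension zero, all of whose components are linear. We choose $\#\cP$ large enough for the claim to apply at every step, and for the last $N'$ to be at least the last level. Then every remaining $x$ lies on a linear component $\Lambda$ of a set $V(S,x)$ in one of these systems, with $l_1\leq\#S<l_1+j$. By \eqref{eq:count} there are $O(q^{j-1})$ triples $(S,\xi,\Lambda)$. So, with $O(q^{j-1})$ exceptions, $\Lambda(\cB)$ contains a second point congruent to $x$ modulo $\nu_S$. The line through the two points lies in $X$ and has height at most $q/\nu_S\leq q^{1/j-\eta}$.
\end{proof}

\subsection{Finishing the proof}

\begin{lem}\label{lem:linear}
Any $O(q)$ linear subvarieties of $X$ of dimension $j-1$ together contain $O(q^{j-1})$ points of $\cB$.
\end{lem}

\begin{proof}
Let $\Lambda$ be one of them, with direction space $U$. If $U$ is not defined over $\QQ$, then $\Lambda(\cB)$ does not span $\Lambda$ and has $O(q^{j-2})$ points. Otherwise, Minkowski's second theorem gives
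\[
\#\Lambda(\cB)\ll q^{j-1}/H(U)+q^{j-2},
\]
where $H(U)$ is the height of $U$ in the Pl\"ucker embedding. A given $U$ occurs at most $d^2$ times, because $\Lambda$ is a component of $\{g=\partial_vg=0\}$ for any non-zero $v\in U$. It remains to show that $\sum_U1/H(U)\ll1$.

The $(j-2)$-planes $\PP(U)$ contained in $X_\infty$ form an algebraic set of degree $O(1)$. Those through a smooth point of $X_\infty$ are components of the tangent hyperplane section, and only finitely many lie in the singular locus. So this set has dimension at most one. Any curve in it sweeps out $X_\infty$, so that a general line meets at least $d$ of its members. Such a curve therefore has Pl\"ucker degree at least $d\geq3$. By \eqref{eq:bcn} there are $O(H^{3/4})$ spaces $U$ of height at most $H$, and the sum is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small} for large $g$]
For $v\in X_\infty$, let $X_v$ be the union of the lines in $X$ with direction $v$. It has degree $O(1)$, and dimension at most $j-1$ since $\partial_vg\neq0$. By Proposition \ref{prop:ramsey}, it suffices to count the points on the $X_v$ with $v$ rational of height at most $q^{1/j-\eta}$. By \eqref{eq:triv} there are $O(q)$ such $v$. The components of dimension at most $j-2$ thus contribute $O(q^{j-1})$. So do the linear components of dimension $j-1$, by Lemma \ref{lem:linear}.

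If $j\leq3$ there are no other components, since each component is stable under translations along $v$ and under homotheties centred at $a$. If $j=4$, the other components are the affine parts of curved cones. Those contained in $Z_0$ contribute $O(q^3)$ in total, by Lemma \ref{lem:cones} and \eqref{eq:triv}. For the rest, $v$ lies in $Z_1\cap X_\infty$, which has dimension at most one. There are $O(q^{1/2-2\eta})$ such $v$, and each contributes $O(q^{5/2+\eta})$ by \eqref{eq:pila}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small} when $g$ is not large]
Now $j\leq3$, and $X$ is a cone with vertex $a$. Consider the lattice of integral affine-linear forms vanishing at $a$, with the norm $\lVert\cdot\rVert_q$. By \cite[Lemma 1(iii)]{HB} it has a basis $\ell_0,\dots,\ell_j$, with norms $\mu_0\leq\dots\leq\mu_j$, such that $\lVert\sum y_i\ell_i\rVert_q\asymp\max|y_i|\mu_i$. These forms are non-constant, so $\mu_0\geq q$.

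The lattice is primitive, so $g=F(\ell_0,\dots,\ell_j)$ for an integral form $F=\sum F_\alpha y^\alpha$, which is irreducible and non-degenerate. The tuple $(\ell_i(qt)/\mu_i)_i$ lies in a fixed compact set of linearly independent tuples, so $\lVert g\rVert_q\asymp\max|F_\alpha|\mu^\alpha$. In particular
\[
T:=\max\{\mu^\alpha:F_\alpha\neq0\}\ll q^{d+\tau_j}.
\]
The map $t\mapsto y=(\ell_i(t))_i$ sends $X(\cB)$ injectively to integral zeros of $F$ with $|y_i|\ll\mu_i$.

Let $j=2$, and put $V=\mu_0\mu_1\mu_2$. By \cite[Theorem 3]{HB}, the number of primitive zeros of $F$ with $|y_i|\ll\mu_i$ is $O_\varepsilon(V^{1/d+\varepsilon}T^{-1/d^2})$. Since $y_0\nmid F$ we have $T\geq\mu_1^d$, and since $y_2$ occurs in $F$ we have $T\geq\mu_0\mu_2q^{d-2}$. Hence $V\leq T^{1+1/d}q^{2-d}$ and
\[
V^{1/d}T^{-1/d^2}\leq(Tq^{2-d})^{1/d}\ll q^{29/30}.
\]
So $X(\cB)$ lies on $O(q)$ lines of $X$ through $a$, and Lemma \ref{lem:linear} applies.

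Let $j=3$. Since $y_3$ occurs in $F$, we have $\mu_3\leq Tq^{1-d}$, so $|y|\leq H$ for some $H\ll q^{21/20}$. Let $R\leq2H$ be a power of two. By \cite[Theorem 3.1.1]{CCDN}, the rational points of height at most $R$ on the projective surface $F=0$ lie on a curve in this surface of degree $M\ll R^{3/(2\sqrt d)}\leq R^{\sqrt3/2}$. We apply \eqref{eq:bcn} to its non-linear components, separating those of degree at most $20$ from the others. Together they contain
\[
\ll(MR+M^2R^{1/10})(\log3R)^\kappa\ll R^{15/8}
\]
such points. A point of height greater than $R/2$ arises from $O(H/R)$ vectors $y$. Summing over $R$, these components account for $O(H^{15/8})=O(q^2)$ points of $X(\cB)$. The linear components, for all $R$ together, give $O(H^{7/8})=O(q)$ planes in $X$, and Lemma \ref{lem:linear} applies to these.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:aff}}\label{sec:proofs}

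\subsection{Sparse slices}
For $v=(v_1,\dots,v_r)\in(\AA^n)^r$ and $t\in\AA^r$ put $tv=\sum t_iv_i$. Write $\lVert v\rVert_1$ for the sum of the absolute values of all entries of $v$. The next two lemmas are the source of the uniformity in $n$.

\begin{lem}\label{lem:sparse}
A non-zero polynomial $P$ of degree at most $D$ over $\overline\QQ$, in any number of variables, is non-zero at some integral point $v$ with $\lVert v\rVert_1\leq D$.
\end{lem}

\begin{proof}
Write $P=\sum c_\alpha\binom v\alpha$, and choose $\alpha$ with $c_\alpha\neq0$ and $\lVert\alpha\rVert_1$ minimal. Then $P(\alpha)=c_\alpha$.
\end{proof}

\begin{lem}\label{lem:slice}
Let $v\in(\ZZ^n)^r$ and $Z\subseteq\cB\subseteq\ZZ^n$. Suppose that for each $x\in Z$ there are at most $Aq^{r-2}$ points $t\in\ZZ^r$ with $|t|<q$ and $x+tv\in Z$. Then $\#Z\leq\exp(\lVert v\rVert_1)\,Aq^{n-2}$.
\end{lem}

\begin{proof}
Map $(x,t)\in Z\times\{0,\dots,q-1\}^r$ to $x-tv$. The fibres have at most $Aq^{r-2}$ elements. The $l$-th coordinate of the image takes at most $q(1+\sum_i|v_{il}|)$ values, so the image has at most $q^n\exp(\lVert v\rVert_1)$ elements.
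\end{proof}

Let $f$ be as in Theorem \ref{thm:aff}, so that $n\geq3$. Put $X=\{f=0\}$ and $f_{x,v}(t)=f(x+tv)$. By Bertini's theorem, $h(f)(tv)$ is irreducible of degree $d$ for general $v$ when $r\geq3$.

\subsection{Large degree}
We need two classical results. By the Cayley--Salmon theorem (see \cite{Kol}), an irreducible surface in $\AA^3$ is ruled if through each of its points there is a line on which its equation vanishes to order at least four. By a theorem of B.~Segre (see \cite{Rog}), an irreducible projective variety of dimension $i$ and degree at least three that contains a $(2i-3)$-dimensional family of lines is the union of a one-parameter family of $(i-1)$-planes.

\begin{proof}[Proof of Theorem \ref{thm:aff} for $d>k$]
Take $r=3$. For general $(x,v)\in X\times\AA^{3n}$, the surface $f_{x,v}=0$ is a general surface section of $X$, and $t=0$ is a general point on it. By Lemma \ref{lem:generic}, some Wronskian $W(x,v)$ of $f_{x,v}$ at $t=0$ is not identically zero on $X\times\AA^{3n}$. It has degree $O(d)$ in $x$, but degree $O(1)$ in $v$. We define a second polynomial $\Phi$ with the same properties.

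\emph{Case 1: the general surface section is not ruled.} Let $\Phi(x,v)$ be the resultant of the homogeneous parts of $f_{x,v}$ of degrees $1$, $2$ and $3$. By the Cayley--Salmon theorem it is not identically zero on $X\times\AA^{3n}$. Where it is non-zero, no line of $\{f_{x,v}=0\}$ passes through $0$.

\emph{Case 2: the general surface section is ruled.} The lines on the closure $\overline X\subseteq\PP^n$ form a family of dimension at least $4(n-3)+1-2(n-3)=2(n-1)-3$. By Segre's theorem, $\overline X$ is swept out by a complete irreducible curve $C$ of linear spaces $\Pi$ of codimension two. None of them lies at infinity, since $h(f)$ is irreducible. A general point of $X$ lies on only one of them, since the general surface section is not doubly ruled. So a general line meets $d$ members, and $C$ has Pl\"ucker degree $d$.

If $\Pi$ is given by $a_0+a\cdot x=b_0+b\cdot x=0$, let $\gamma_v(\Pi)$ be the cross product of $(a\cdot v_i)_i$ and $(b\cdot v_i)_i$. It is linear in the Pl\"ucker coordinates of $\Pi$ and quadratic in $v$. When it is non-zero, it is the direction of the line $\{t:x+tv\in\Pi\}$. For general $v$, these directions fill the irreducible plane curve $h(f)(tv)=0$ of degree $d$. So there are $\Pi_1,\dots,\Pi_6\in C$ such that the determinant $\Phi(v)$ of the six quadratic monomials at the six vectors $\gamma_v(\Pi_i)$ is a non-zero polynomial in $v$. Its degree is $24$.

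In both cases, Lemma \ref{lem:sparse} gives an integral $v$ with $\lVert v\rVert_1=O(1)$ such that $W\Phi$, as a polynomial in $x$, does not vanish on all of $X$. Fix this $v$. By \eqref{eq:triv}, $W\Phi$ has $O(d^2q^{n-2})$ zeros in $X(\cB)$. Let $Z$ be the set of the other points of $X(\cB)$, and let $x\in Z$. By Lemma \ref{lem:slice}, it suffices to show that there are $O(d^2q)$ points $t\in\ZZ^3$ with $|t|<q$ and $x+tv\in Z$.

Each such $t$ is an ordinary zero of $f_{x,v}$. It lies on a unique component, which is therefore defined over $\QQ$, and which has degree greater than $k$. We apply Proposition \ref{prop:surface} to these components. All but $O(d^2q)$ of the points $t$ then lie on lines of $\{f_{x,v}=0\}$ of height at most $2q$. In Case 1 no line passes through such a $t$, and we are done.

In Case 2, call $\{t:x+tv\in\Pi\}$ a \emph{generator} if $\gamma_v(\Pi)\neq0$. If $\gamma_v(\Pi)=0$, this set is empty or a plane, and contains no ordinary point. So every ordinary point lies on a generator. The closure $C'$ of the set of generators is an irreducible curve of lines in $\PP^3$. It sweeps out an irreducible surface $S'$ containing all ordinary points, so $\deg S'>k$. Since $C$ is complete, each line of $C'$ is mapped into some $\Pi$, and is thus a generator if it contains an ordinary point.

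There are at most two lines on $S'$ that do not belong to $C'$. Indeed, such a line meets infinitely many members of $C'$, hence all of them. If two such lines met, then $S'$ would be a plane, or all members of $C'$ would pass through the common point and the two lines would be among them. Three pairwise skew lines of this kind would force $S'$ to be a quadric. These lines contribute $O(q)$ points.

Finally, $\Phi(v)\neq0$ implies that $\gamma_v$ maps $C$ dominantly to a plane curve $\Gamma$ of degree $e\geq3$. If $\mu$ is the degree of this linear projection, then $\mu e\leq d$. A point of multiplicity $b$ on $\Gamma$ has at most $\mu b$ preimages, and the multiplicities of the singular points add up to at most $e^2$. By \eqref{eq:bcn}, the number of generators of height at most $H$ is at most
\[
\mu\,(N(\Gamma,H)+e^2)\ll d^2H^{3/4}.
\]
A line of height $H\leq2q$ contains $O(q/H)$ of the points $t$. Dyadic summation gives $O(d^2q)$.
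\end{proof}

\subsection{Small degree}
Since $k$ is absolute, constants depending only on $d$ are now absolute as well.

\begin{lem}\label{lem:constr}
Let $\Omega$ be a constructible set of polynomials of degree at most $d$ in $r$ variables. Suppose that $f_{x,v}\in\Omega$ for general $(x,v)\in X\times\AA^{rn}$. Then there is an integral $v$ with $\lVert v\rVert_1=O_{d,\Omega}(1)$ such that $f_{x,v}\in\Omega$ for all but $O_{d,\Omega}(q^{n-2})$ points $x\in X(\cB)$.
\end{lem}

\begin{proof}
Write $\Omega$ as a finite union of sets $\{P_1=\dots=P_a=0,\ P\neq0\}$. One of them contains $f_{x,v}$ for a dense set of $(x,v)$ in the irreducible variety $X\times\AA^{rn}$. On this variety the $P_i(f_{x,v})$ vanish identically, while $P(f_{x,v})$ does not. The latter has degree $O_{d,\Omega}(1)$ in $(x,v)$. Apply Lemma \ref{lem:sparse} and \eqref{eq:triv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aff} for $d\leq k$]
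If $d\geq5$, take $r=3$, and let $\Omega$ consist of the polynomials $g$ of degree $d$ with $h(g)$ irreducible. By \cite[Theorem 4]{CCDN}, an integral $g\in\Omega$ has $O_d(q)$ integral zeros with $|t|<q$. Lemmas \ref{lem:constr} and \ref{lem:slice} give the result.

Now let $f$ be homogeneous with $d\geq3$, and let $\rho$ be the codimension of the rational subspace $\{w:\partial_wf=0\}$. Since $f$ is irreducible, $\rho\geq3$. If $\rho\leq4$, take for $v$ a tuple of $\rho$ coordinate vectors spanning a complement of this subspace. Then $f_{x,v}$ is admissible for every $x\in\ZZ^n$, and we conclude by Theorem \ref{thm:small} and Lemma \ref{lem:slice}.

If $\rho\geq5$, take $r=5$, and let $\Omega$ be the constructible set of admissible polynomials in five variables. By Theorem \ref{thm:small} and Lemma \ref{lem:slice}, it suffices to verify the hypothesis of Lemma \ref{lem:constr}.

First, a non-degenerate form $F$ in $b$ variables stays non-degenerate on a general hyperplane. For if $\partial_wF$ vanishes on a hyperplane containing $w\neq0$, then $F(w)=0$ by Euler's formula. Each $w$ allows only finitely many such hyperplanes, so they form a family of dimension at most $b-2$. Hence $f(tv)$ is irreducible and non-degenerate for general $v$.

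For such $v$ and any $x$, the form $f(zx+tv)$ in $(z,t)$ defines an irreducible hypersurface in $\PP^5$. Moving $(x,v)$ by a general element of $\mathrm{GL}_6$ amounts to choosing a general hyperplane at infinity. By Lemma \ref{lem:cones}, the resulting polynomial is admissible. So $f_{x,v}\in\Omega$ on a dense constructible subset of $\AA^{6n}$. This condition is invariant under $x\mapsto x+tv$, and a general slice meets $X$. It therefore holds for general $(x,v)\in X\times\AA^{5n}$.
\end{proof}

\subsection{Proof of the main result}
The following will be proved in Section \ref{sec:proj}.

\begin{prop}\label{prop:proj}
Let $Y\subseteq\AA^{n+1}$ be the cone over a geometrically integral variety over $\QQ$ of dimension $m$ and degree $d\geq3$. For each box $\cB$ of side $q$ there are an absolutely irreducible integral form $F$ in $m+2$ variables, of degree $e$ with $3\leq e\leq d$, and a box $\cB'$ of side $q$, such that
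\[
\#Y(\cB)\leq2d^2q^m+64\,\frac de\,\#\{y\in\cB':F(y)=0\}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Y$ be the affine cone over $X$, and put $m=\dim X$ and $q=2\lfloor B\rfloor+1$. Then $N(X,B)\leq\#Y(\cB)$ for the box $\cB$ of side $q$ centred at the origin. If $X$ is geometrically integral, Proposition \ref{prop:proj} and Theorem \ref{thm:aff} give $\#Y(\cB)\ll d^2q^m$.

Otherwise, the rational points of $Y$ lie on each of its conjugate components. Take a hypersurface of degree at most $d$ containing one component but not another, and intersect it with the latter. Then \eqref{eq:triv} gives $\#Y(\cB)\leq d^2q^m$.
\end{proof}

\section{Reduction to hypersurfaces via a sparse projection}\label{sec:proj}

The birational projections of \cite[Section 5]{CCDN} enlarge the box by a factor depending on $n$ and $d$. We only ask that the image have degree at least three. As in \cite{Deh}, we allow the degree to drop and pull exceptional hypersurfaces back to $Y$.

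\begin{lem}\label{lem:proj}
For $Y$ as in Proposition \ref{prop:proj}, there is an integral linear map $\pi:\AA^{n+1}\to\AA^{m+2}$ that sends each box of side $q$ into a union of $64$ boxes of side $q$, and such that the closure of $\pi(Y)$ is a hypersurface of degree at least three.
\end{lem}

\begin{proof}
Choose $m+1$ coordinates that are algebraically independent on $Y$. If the linear span of $Y$ has dimension $m+2$, one more coordinate gives a projection that is injective on this span, and we are done.

Otherwise, two more coordinates give a projection such that the closure $Y_1\subseteq\AA^{m+3}$ of the image has codimension two and lies in no hyperplane. By Castelnuovo's classical bound, the quadratic forms vanishing on $Y_1$ form a space of dimension $b\leq3$. Let $Q_1,\dots,Q_b$ be a basis, viewed as symmetric matrices. Each non-zero combination has rank at least three, since $Y_1$ lies in no union of two hyperplanes. The kernels of these combinations thus sweep out a set of dimension at most $m+2$. So some $b\times b$ minor of $(Q_1w,\dots,Q_bw)$ is a non-zero polynomial in $w$, of degree at most three; for $b=0$ we take the constant $1$.

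Multiply this polynomial by a non-zero linear form vanishing on the proper subspace of vectors $w$ along which $Y_1$ is translation invariant. By Lemma \ref{lem:sparse}, the product is non-zero at some integral $w$ with $\lVert w\rVert_1\leq4$. Say $w_1\neq0$. Project along $w$ by sending $y$ to $(y_i')_{i>1}$, where $y_i'=w_1y_i-w_iy_1$ if $w_i\neq0$, and $y_i'=y_i$ otherwise. At most three coordinates are stretched, each by a factor at most four.

Since $Y_1$ is not invariant along $w$, the closure of its image is a hypersurface. The preimage of this hypersurface contains $Y_1$ and is invariant along $w$. It is not a hyperplane, and by the choice of $w$ it is not a quadric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:proj}]
Let $Y'=\{F=0\}$ be the closure of $\pi(Y)$, of degree $e$, and let $\mu$ be the degree of $Y\to Y'$. Pulling back a general line gives $\mu e\leq d$. By Zariski's main theorem, a finite fibre over a smooth point of $Y'$ has at most $\mu$ points. In view of Lemma \ref{lem:proj}, it remains to show that at most $2d^2q^m$ points of $Y(\cB)$ lie in other fibres.

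Let $x=(x_0,\dots,x_m)$ be coordinates of $\pi$ that are algebraically independent on $Y$. Only finitely many fibres of $x|_Y$ meet $\cB$. Choose a linear form $z$ that is non-constant on each positive-dimensional component of each of them. The image of $Y$ under $(x,z)$ satisfies a non-trivial equation $P(x,z)=0$ of degree at most $d$. Let $a(x)$ be a non-zero coefficient of $P$, viewed as a polynomial in $z$. It vanishes whenever one of these fibres is infinite.

If $\partial F$ is a non-zero partial derivative of $F$, the points in question are thus zeros of $a(x)\cdot(\partial F)\circ\pi$. This polynomial has degree at most $2d$ and does not vanish on $Y$, so \eqref{eq:triv} applies.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $X\subseteq\PP^{m+1}$ be given by
\[
x_1\cdots x_d=y_1\cdots y_d,
\]
the remaining $m+2-2d$ coordinates being free. The equation is linear in $x_1$ with coprime coefficients, so it is absolutely irreducible. Put $q=2B+1>d$. Consider the integral vectors in $[-B,B]^{m+2}$ in which exactly one $x_i$ and exactly one $y_l$ vanish. They satisfy the equation, and their number is
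\[
d^2q^m(1-1/q)^{2d-2}\geq\exp(-2)\,d^2q^m.
\]
At least four of their coordinates range freely over the non-zero integers of $[-B,B]$. So the proportion of imprimitive vectors among them is at most $\sum_pp^{-4}<1/10$. Each rational point corresponds to two primitive vectors, and $\frac9{20}\exp(-2)>\frac1{20}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCK} G.~Binyamini, R.~Cluckers and F.~Kato, \emph{Sharp bounds for the number of rational points on algebraic curves and dimension growth, over global fields}, Proc. Lond. Math. Soc. (2025), arXiv:2401.03982.

\bibitem{BCN} G.~Binyamini, R.~Cluckers and D.~Novikov, \emph{Bounds for rational points on algebraic curves, optimal in the degree, and dimension growth}, Int. Math. Res. Not. (2024), arXiv:2302.04209.

\bibitem{BHS} T.~D. Browning, D.~R. Heath-Brown and P.~Salberger, \emph{Counting rational points on algebraic varieties}, Duke Math. J. \textbf{132} (2006), 545--578.

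\bibitem{CCDN} W.~Castryck, R.~Cluckers, P.~Dittmann and K.~H. Nguyen, \emph{The dimension growth conjecture, polynomial in the degree and without logarithmic factors}, Algebra Number Theory \textbf{14} (2020), 2261--2294.

\bibitem{CDHNV} R.~Cluckers, P.~D\`ebes, Y.~I. Hendel, K.~H. Nguyen and F.~Vermeulen, \emph{Improvements on dimension growth results and effective Hilbert's irreducibility theorem}, arXiv:2311.16871.

\bibitem{CG} R.~Cluckers and I.~Glazer, \emph{Eventual tightness of projective dimension growth bounds: quadratic in the degree}, arXiv:2409.08776.

\bibitem{Deh} L.~Dehennin, \emph{Improved, sublinear projective Schwartz-Zippel and (sub)quadratic dimension growth bounds in arbitrary codimension}, arXiv:2602.23942.

\bibitem{EV} J.~Ellenberg and A.~Venkatesh, \emph{On uniform bounds for rational points on nonrational curves}, Int. Math. Res. Not. (2005), 2163--2181.

\bibitem{HB} D.~R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. \textbf{155} (2002), 553--595.

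\bibitem{HL} J.~Huang and C.~Liu, \emph{The dimension growth conjecture in degree three}, arXiv:2612.12301.

\bibitem{Kol} J.~Koll\'ar, \emph{Szemer\'edi--Trotter-type theorems in dimension 3}, Adv. Math. \textbf{271} (2015), 30--61.

\bibitem{Mum} D.~Mumford, \emph{Varieties defined by quadratic equations}, Questions on Algebraic Varieties (C.I.M.E., Varenna, 1969), Cremonese, Rome, 1970, 29--100.

\bibitem{Pila} J.~Pila, \emph{Density of integral and rational points on varieties}, Ast\'erisque \textbf{228} (1995), 183--187.

\bibitem{Rog} E.~Rogora, \emph{Varieties with many lines}, Manuscripta Math. \textbf{82} (1994), 207--226.

\bibitem{Sal07} P.~Salberger, \emph{On the density of rational and integral points on algebraic varieties}, J. Reine Angew. Math. \textbf{606} (2007), 123--147.

\bibitem{Sal15} P.~Salberger, \emph{Uniform bounds for rational points on cubic hypersurfaces}, Arithmetic and Geometry, London Math. Soc. Lecture Note Ser. \textbf{420}, 2015, 401--421.

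\bibitem{Sal23} P.~Salberger, \emph{Counting rational points on projective varieties}, Proc. Lond. Math. Soc. \textbf{126} (2023), 1092--1133.

\bibitem{Walsh} M.~N. Walsh, \emph{Bounded rational points on curves}, Int. Math. Res. Not. (2015), 5644--5658.

\end{thebibliography}

\end{document}
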